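\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Pol}{Pol}

\begin{document}
\title{A note on irrational partial zeta values in almost every weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $\varepsilon>0$ and almost all odd integers $k$, there is a residue class modulo some $q\leqslant k^{1/4+\varepsilon}$ over whose non-zero elements the sum of $|n|^{-k}$ is irrational. This follows from an upper bound for the number of linear relations, among different weights, that the odd parts of Hurwitz zeta values can satisfy at several rational points at once. With a single point, the same argument gives at least $\frac{1}{100}s^{2/3}/(\log s)^{1/3}$ irrational numbers among $\zeta(3),\zeta(5),\ldots,\zeta(s)$ for large odd $s$.

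In place of the usual explicit rational functions we use meromorphic functions of the Hurwitz parameter. They are built by Siegel's lemma and controlled by a sharp zero estimate for their difference equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Euler evaluated $\zeta(k)$ at every positive even integer $k$, and by Lindemann's theorem all these values are transcendental. The values at odd integers $k\geqslant3$ are expected to be transcendental too. However, it is not known that even a positive proportion of them is irrational.

Let us recall what is known. Ap\'ery \cite{Ap79} proved the irrationality of $\zeta(3)$, and in 2026 Fauzan \cite{Fa26} posted a proof for $\zeta(5)$. Write $\mathcal N(s)$ for the number of odd $k\in[3,s]$ with $\zeta(k)\notin\Q$. Ball and Rivoal \cite{BR01} obtained $\mathcal N(s)\gg\log s$ by summing over the positive integers rational functions of the shape
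\[
\text{constant}\times\frac{\prod_{j=0}^{(2r+1)n}(t-rn+j)}{\prod_{j=0}^{n}(t+j)^{s+1}}.
\]
Zudilin \cite{Zu18}, Sprang \cite{Sp18}, and Fischler, Sprang and Zudilin \cite{FSZ19} placed further zeros at non-integral rational points, which lets one eliminate unwanted zeta values. Lai and Yu \cite{LY20} used a numerator of the shape
\[
(t-rn)\prod_{\substack{1\leqslant a\leqslant b,\ \gcd(a,b)=1\\ \varphi(b)\leqslant B}}\ \prod_{j=0}^{(2r+1)n-1}\Big(t-rn+j+\frac ab\Big)
\]
and reached $\mathcal N(s)\gg\sqrt{s/\log s}$. Fischler \cite{Fi21} proved a bound of the same order for linear independence, with a rational function supplied by Siegel's lemma. Most recently, Fischler, Lai, Sprang and Zudilin \cite{FLSZ26} used Hankel determinants to show $\mathcal N(s)\geqslant2.78\sqrt{s\log\log s/\log s}$ for large $s$.

The odd zeta values are the first members of a larger family. For an integer $k\geqslant2$ and a rational number $x\in[0,1)$, put
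\[
\zeta^-(k,x)=\sum_{\substack{m\in\Z\\ m+x\neq0}}\frac{\sgn(m+x)}{(m+x)^k}.
\]
For odd $k$ this is a partial zeta value:
\[
\zeta^-\Big(k,\frac aq\Big)=q^k\sum_{\substack{n\in\Z\setminus\{0\}\\ n\equiv a\ ({\rm mod}\ q)}}\frac1{|n|^{k}},\qquad \zeta^-(k,0)=2\zeta(k).
\]
For $x\neq0$ it is the \emph{odd part} $\zeta(k,x)-(-1)^k\zeta(k,1-x)$ of a Hurwitz zeta value. The combination with the opposite sign is an algebraic multiple of $\pi^k$, so the odd part is where the difficulty lies. Li \cite[Theorem 1]{Li26} showed that the numbers $\zeta^-(k,a/q)$, $\gcd(a,q)=1$, span a space of dimension $\gg\sqrt{q/(k\log q)}$ modulo $\Q$ when $k\log q=o(q)$. This gives an irrational value of weight $k$ once the modulus is much larger than $k\log k$. (An appendix of \cite{Li26} derives more from an external statement, which we have not checked and do not use.)

We show that for almost all weights a far smaller modulus is enough.

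\begin{theorem}\label{ThmAlmostAll}
Let $0<\varepsilon<1/4$. Apart from $O_\varepsilon(s^{1-4\varepsilon}\log s)$ exceptions, every integer $k\in[2,s]$ has the following property: $\zeta^-(k,x)$ is irrational for some rational $x\in[0,1)$ of denominator at most $k^{1/4+\varepsilon}$.
\end{theorem}

This is a consequence of a statement about linear relations. In the rest of the note, $\X$ is a set of $M\geqslant1$ rational numbers in $[0,1)$, all of denominator at most $B$.

\begin{theorem}\label{ThmRelations}
Let $s\geqslant2$. The vectors $(c_2,\ldots,c_s)\in\Q^{s-1}$ such that
\[
\sum_{k=2}^s c_k\,\zeta^-(k,x)\in\Q\qquad\text{for all }x\in\X
\]
form a vector space of dimension at most $16\,(1+8s/M)^2\log((s+1)B)$.
\end{theorem}

The bound is $o(s)$ as soon as $M$ is slightly larger than $\sqrt{s\log s}$, provided $B$ is at most a fixed power of $s$. For a single modulus we obtain the following.

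\begin{corollary}\label{CorModulus}
Let $s\geqslant2$, $q\geqslant3$ and $1\leqslant M\leqslant\varphi(q)$. For all $k\in[2,s]$, with at most
\[
32\,(1+8s/M)^2\log((s+1)q)
\]
exceptions, the number $\zeta^-(k,a/q)$ is irrational for at least $\frac12\lfloor\varphi(q)/M\rfloor$ of the integers $a\in[1,q]$ coprime to $q$.
\end{corollary}

In particular, a large modulus $q$ carries an irrational value in almost every weight up to $q^{2-\varepsilon}$, whereas the range in \cite[Theorem 1]{Li26} stops below $q/\log q$. With fewer points we lose density one but keep a power of $s$.

\begin{theorem}\label{ThmCount}
Let $s$ be larger than an absolute constant, and suppose that $B\leqslant s$ and $M\leqslant\sqrt{s\log s}$. Then at least
\[
\frac1{100}\,\frac{(sM)^{2/3}}{(\log s)^{1/3}}
\]
integers $k\in[2,s]$ satisfy $\zeta^-(k,x)\notin\Q$ for some $x\in\X$. In particular, $\X=\{0\}$ gives $\mathcal N(s)\geqslant\frac1{100}s^{2/3}/(\log s)^{1/3}$.
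\end{theorem}

One would really like Theorem \ref{ThmAlmostAll} with denominator $1$, or at least $\mathcal N(s)\geqslant s^{1-o(1)}$. We do not obtain this. We reach density one only by letting the modulus grow with the weight.

The proof follows the classical scheme of Gel'fond and Schneider: auxiliary function, extrapolation, zero estimate. Several ingredients come from the works above. The use of Siegel's lemma for zeta values is due to Fischler \cite{Fi21}, as is the observation that the relevant denominators grow like $s^{O(n)}$ rather than $e^{sn}$. Our removal of poles plays the role of the zeros in Sprang's arithmetic lemma \cite{Sp18,FSZ19}. The zero estimate is a difference analogue of Shidlovskii's lemma \cite{Sh89}. It relies on a first order difference equation having no rational solution, an argument also found in \cite{FLSZ26,Li26}. The point of our construction is to let many weights share the cost of removing the poles, and then to use the same pole-free expression at many rational points and in many shifted weights.

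The note is organized as follows. Section \ref{SecAux} defines the auxiliary functions and states the main inequality. Section \ref{SecArith} deals with denominators, Section \ref{SecAnalysis} with sizes, and Section \ref{SecZero} with the number of zeros. The theorems are proved in Section \ref{SecProof}. Section \ref{SecRemarks} locates the loss that keeps the modulus from being smaller.

\section{Auxiliary functions and linear forms}\label{SecAux}

Besides $\X$, we fix integers $s\geqslant2$, $\alpha\geqslant1$ and $\sigma\geqslant1$. There will be $\alpha$ auxiliary functions, and $\sigma$ will be their order of vanishing. Theorem \ref{ThmRelations} needs only $\alpha=\sigma=1$. Put
\[
T=\alpha\sigma M,\qquad L=4\log\big((s+\sigma)B\big).
\]
We write $[w^e]$ for the coefficient of $w^e$ in a power series. For a Laurent polynomial $f(y)=\sum_{k\geqslant2}c_ky^{-k}$, a point $x\in\X$ and small $w$, let
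\begin{equation}\label{DefZ}
Z_x(f;w)=\sum_{\substack{m\in\Z\\ m+x\neq0}}\sgn(m+x)f(m+x+w)=\sum_{e\geqslant0}\Big(\sum_kc_k\binom{-k}{e}\zeta^-(k+e,x)\Big)w^e.
\end{equation}

\begin{definition}
A Laurent polynomial $f(y)=\sum_{k=\alpha+1}^sc_ky^{-k}$ with rational coefficients is \emph{admissible} if
\[
[w^e]\,Z_x(y^af;w)\in\Q\qquad\text{for all }0\leqslant a<\alpha,\quad 0\leqslant e<\sigma,\quad x\in\X.
\]
We denote by $\V$ the space of admissible Laurent polynomials. For $S\leqslant s$, we denote by $\V_S$ the subspace of those with a pole of order at most $S$, and we put $\omega_S=\dim\V_S$.
\end{definition}

All our results follow from one inequality.

\begin{proposition}[main inequality]\label{PropMain}
If $\V\neq0$, then
\[
\alpha+\dim\V\leqslant\frac{4L\,(8s+\alpha\sigma M)^2}{\alpha\,\sigma^2M^2}.
\]
\end{proposition}

Fix $S\leqslant s$ with $\omega=\omega_S\geqslant1$, and a basis $f_1,\ldots,f_\omega$ of $\V_S$ with integer coefficients. Let $n\geqslant s$ be an integer, let $N=16n$, and let $D\geqslant2N$ be an integer. We choose $S$ and $D$ in Section \ref{SecProof}, where $n$ tends to infinity. Until the end of the proof of Proposition \ref{PropMain}, implied constants may depend on all the fixed data, but not on $n$ or $D$.

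Let $\epsilon_m=1$ for $m\leqslant0$ and $\epsilon_m=-1$ for $m\geqslant1$. For $f(y)=\sum_{k\geqslant2}c_ky^{-k}$, the series
\[
G(f;t)=\sum_{m\in\Z}\epsilon_mf(t-m)
\]
defines a meromorphic function of $t$ with poles only at integers. It satisfies
\begin{equation}\label{DiffEq}
G(f;t+1)=G(f;t)-2f(t).
\end{equation}

\begin{definition}\label{DefAux}
Given polynomials $R_0,\ldots,R_{\alpha-1},P_1,\ldots,P_\omega\in\Q[t]$ of degree at most $D$, put
\[
F(t,y)=\sum_{\nu=1}^\omega P_\nu(t)f_\nu(y).
\]
For $0\leqslant a<\alpha$, define the \emph{auxiliary function}
\begin{equation}\label{DefA}
A_a(t)=R_a(t)+\sum_{\nu=1}^\omega P_\nu(t)G(y^af_\nu;t)=R_a(t)+\sum_{m\in\Z}\epsilon_m(t-m)^aF(t,t-m).
\end{equation}
We call $F$ \emph{pole-free} if $F(t,t-m)$ is a polynomial in $t$ for every integer $m$ with $|m|\leqslant N$.
\end{definition}

We expand each $R_a$ and each $P_\nu$ in the basis $b_l(t)=\binom tl$, $0\leqslant l\leqslant D$. The $(\alpha+\omega)(D+1)$ coefficients of these expansions are called the \emph{unknowns}. For an integer $u\geqslant1$, let
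\[
\Theta_u=\{j+x\mid j\in\Z,\ -u\leqslant j<u,\ x\in\X\}.
\]
This is a set of $2uM$ points of $[-u,u]$.

We need two families of linear forms in the unknowns. For $|m|\leqslant N$ and $1\leqslant i\leqslant S$, let $\pi_{i,m}$ be the coefficient of $(t-m)^{-i}$ in the Laurent expansion of $F(t,t-m)$ at $t=m$. Thus $F$ is pole-free exactly when all the $\pi_{i,m}$ vanish.

Next, let $\Pol$ denote the polynomial part of a rational function of $t$, and put
\[
E_{a,m}(t)=\Pol\big((t-m)^aF(t,t-m)\big).
\]
For $0\leqslant a<\alpha$, $0\leqslant e<\sigma$ and $\theta\in\Theta_{3n}$ with fractional part $x$, let
\begin{equation}\label{DefRho}
\begin{split}
\rho_{a,e,\theta}=[w^e]\Big(R_a(\theta+w)&+\sum_{\nu=1}^\omega P_\nu(\theta+w)Z_x(y^af_\nu;w)\\
&+\sum_{|m|\leqslant|\theta|}\big(\epsilon_m-\sgn(\theta-m)\big)E_{a,m}(\theta+w)\Big),
\end{split}
\end{equation}
where $\sgn0=0$. Since the $f_\nu$ are admissible, this linear form has rational coefficients.

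\begin{lemma}[linear forms]\label{LemLin}
If $F$ is pole-free, then each $A_a$ is holomorphic in the disc $|t|<N+1$, and
\[
[w^e]\,A_a(\theta+w)=\rho_{a,e,\theta}\qquad(0\leqslant e<\sigma,\ \theta\in\Theta_{3n}).
\]
\end{lemma}

\begin{proof}
For $|m|\leqslant N$, the function $(t-m)^aF(t,t-m)$ is a polynomial, so it equals $E_{a,m}(t)$. By \eqref{DefA} this gives the first claim. In \eqref{DefA}, write
\[
\epsilon_m=\sgn(\theta-m)+\big(\epsilon_m-\sgn(\theta-m)\big).
\]
As $m$ runs over $\Z$, the number $\theta-m$ runs over $x+\Z$. So the first summand contributes $\sum_\nu P_\nu(\theta+w)Z_x(y^af_\nu;w)$ at $t=\theta+w$. The second summand vanishes for $|m|>|\theta|$, and it contributes the last sum in \eqref{DefRho}.
\end{proof}

\section{Arithmetic lemmas}\label{SecArith}

Let $d_u$ be the least common multiple of $1,\ldots,u$, with $d_0=1$. Put $r=s+\sigma$ and
\[
\Delta=\prod_{i=1}^rd_{\lfloor D/i\rfloor},\qquad\text{so that}\qquad v_p(\Delta)=\sum_{u\geqslant1}\min\Big(r,\Big\lfloor\frac D{p^u}\Big\rfloor\Big)
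\]
for every prime $p$. Hanson's inequality $d_u\leqslant3^u$ \cite{Ha72} gives $\log\Delta\leqslant D(1+\log r)\log3$. Since $N\leqslant D/2$ and $r\geqslant3$, it follows that
\begin{equation}\label{BoundL}
B^{2D}\,\Delta\,2^{N+D}\leqslant e^{LD}.
\end{equation}

We write $P[z_0,\ldots,z_j]$ for the divided difference of order $j$ of a polynomial $P$, repeated points being allowed. The next proposition is a variant of the denominator estimate in \cite{Fi21}. Its proof uses the count of blocks of consecutive factors from \cite[\S3]{LY20}.

\begin{proposition}\label{PropDivided}
Let $0\leqslant l\leqslant D$ and $0\leqslant j\leqslant r$. Let $q\geqslant1$ be an integer, and let $z_0,\ldots,z_j\in\frac1q\Z\cap[-N,N]$. Then
\[
q^{2D}\Delta\cdot b_l[z_0,\ldots,z_j]\in\Z\qquad\text{and}\qquad\big|b_l[z_0,\ldots,z_j]\big|\leqslant2^{N+D}.
\]
\end{proposition}

\begin{proof}
We may assume $j\leqslant l$. Leibniz's rule for divided differences, applied to the linear factors of $b_l$, gives
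\[
b_l[z_0,\ldots,z_j]=\sum_{0\leqslant i_1<\cdots<i_j<l}\ \frac1{l!}\prod_{h=0}^j\ \prod_{i_h<i<i_{h+1}}(z_h-i),
\]
where $i_0=-1$ and $i_{j+1}=l$. Consider one term of this sum. Its $j+1$ inner products have lengths $l_0,\ldots,l_j\geqslant0$ with sum $l-j$.

If $p\mid q$, the term has valuation at least $-l\,v_p(q)-v_p(l!)\geqslant-2D\,v_p(q)$.

If $p\nmid q$, each $z_h$ is a $p$-adic integer, so the $h$-th inner product has valuation at least $v_p(l_h!)=\sum_{u\geqslant1}\lfloor l_h/p^u\rfloor$. For each $u\geqslant1$,
\[
\sum_{h=0}^j\Big\lfloor\frac{l_h}{p^u}\Big\rfloor\geqslant\sum_{h=0}^j\frac{l_h+1-p^u}{p^u}>\frac l{p^u}-j-1.
\]
The left side is a non-negative integer, hence it is at least $\max(0,\lfloor l/p^u\rfloor-j)$. After subtracting $v_p(l!)$, we find that the term has valuation at least
\[
-\sum_{u\geqslant1}\min\big(j,\lfloor l/p^u\rfloor\big)\geqslant-v_p(\Delta).
\]
This proves the first claim.

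For complex $t$ we have
\begin{equation}\label{BoundBinom}
|b_l(t)|\leqslant\binom{N+l}{l}\leqslant2^{N+D}\qquad\text{if }|t|\leqslant N+1.
\end{equation}
The divided difference equals $b_l^{(j)}(\xi)/j!$ for some $\xi\in[-N,N]$. So the second claim follows from Cauchy's inequality on the circle of radius $1$ about $\xi$.
\end{proof}

Let $\kappa\geqslant1$ be a common denominator of the finitely many rational numbers $[w^e]Z_x(y^af_\nu;w)$ with $a<\alpha$, $e<\sigma$, $x\in\X$ and $\nu\leqslant\omega$. It does not depend on $n$ or $D$.

\begin{lemma}[arithmetic lemma]\label{LemArith}
Let $q_\theta\leqslant B$ be the denominator of $\theta\in\Theta_{3n}$. The linear forms
\[
\Delta\,\pi_{i,m}\qquad\text{and}\qquad\kappa\,q_\theta^{2D}\Delta\,\rho_{a,e,\theta}
\]
have integer coefficients of size $O(De^{LD})$.
\end{lemma}

\begin{proof}
The $e$-th Taylor coefficient of a polynomial $P$ at $z$ is $P[z,\ldots,z]$, with $z$ repeated $e+1$ times. The polynomial part of $P(t)(t-m)^{-k}$ is $P[m,\ldots,m,t]$, with $m$ repeated $k$ times. The $e$-th Taylor coefficient of this polynomial part at $\theta$ is therefore $P[m,\ldots,m,\theta,\ldots,\theta]$, a divided difference of order $k+e$.

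Hence the coefficient of any unknown in $\pi_{i,m}$ or in $\kappa\rho_{a,e,\theta}$ is a sum of $O(n)$ terms. Each term is a bounded integer times a divided difference of some $b_l$, of order at most $r$. The points of this divided difference lie in $[-N,N]$. They are integers in the case of $\pi_{i,m}$, and they belong to $q_\theta^{-1}\Z$ in the case of $\rho_{a,e,\theta}$. Now apply Proposition \ref{PropDivided} and \eqref{BoundL}.
\end{proof}

\section{Analysis lemma}\label{SecAnalysis}

\begin{lemma}[analysis lemma]\label{LemAnalysis}
Suppose that the unknowns have absolute value at most $H$, that $F$ is pole-free, and that $\rho_{a,e,\theta}=0$ for all $a<\alpha$, $e<\sigma$ and $\theta\in\Theta_n$. Then
\[
\rho_{a,e,\theta}=O\big(DH\,2^{N+D}e^{-2\sigma Mn}\big)\qquad\text{for all }a<\alpha,\ e<\sigma,\ \theta\in\Theta_{3n}.
\]
\end{lemma}

\begin{proof}
On the circle $|t|=N+\frac12$ we have $|t-m|\geqslant\big|N+\frac12-|m|\big|$ for all $m\in\Z$. All exponents in $y^af_\nu$ are at most $-2$, so $G(y^af_\nu;t)=O(1)$ on this circle. By \eqref{DefA} and \eqref{BoundBinom}, it follows that $A_a(t)=O(DH2^{N+D})$ there.

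By Lemma \ref{LemLin}, the function $A_a(t)/\prod_{\eta\in\Theta_n}(t-\eta)^\sigma$ is holomorphic for $|t|<N+1$. Let $\eta\in\Theta_n$. Then $|t-\eta|\geqslant15n$ on the circle, while $|t-\eta|\leqslant5n$ for $|t|\leqslant3n+1$. The maximum principle gives
\[
A_a(t)=O\big(DH\,2^{N+D}3^{-2\sigma Mn}\big)\qquad\text{for }|t|\leqslant3n+1.
\]
We conclude by Lemma \ref{LemLin} and Cauchy's inequality on the circle of radius $1$ about $\theta$.
\end{proof}

\section{Zero estimate}\label{SecZero}

The next lemma says, in essence, that the number of conditions satisfied by the auxiliary functions cannot exceed the number of unknowns by more than a bounded amount. The argument of Section \ref{SecProof} cannot afford to lose a constant factor here.

\begin{lemma}[zero estimate]\label{LemZero}
Suppose that $F\neq0$ is pole-free and that every $A_a$ vanishes to order at least $\sigma$ at every point of $\Theta_{3n}$. Then there is an integer $S'\leqslant s$ with $\omega_{S'}\geqslant1$ such that
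\[
(\alpha+\omega_{S'})D\geqslant S'(2N-s)+T(6n-s).
\]
\end{lemma}

\begin{proof}
We form a determinant from the shifts of the auxiliary functions and count its zeros.

\smallskip
\emph{Step 1: the shifts.} Consider the $\Q(t)$-vector space $\Q(t)^\alpha\oplus(\Q(t)\otimes\V_S)$. We write its elements as $((U_a(t))_a;K(t,y))$. Define a bijection $\tau$ of this space, semilinear with respect to $t\mapsto t+1$, by
\[
\tau\big((U_a(t))_a;K(t,y)\big)=\big((U_a(t+1)-2t^aK(t+1,t))_a;\,K(t+1,y)\big).
\]
Let $v=((R_a)_a;F)$ and write $\tau^cv=((R_{a,c}(t))_a;F(t+c,y))$. Induction on $c$, using \eqref{DiffEq}, gives
\begin{equation}\label{ShiftA}
A_a(t+c)=R_{a,c}(t)+\sum_{m\in\Z}\epsilon_m(t-m)^aF(t+c,t-m).
\end{equation}
Since $F$ is pole-free,
\begin{equation}\label{ShiftFree}
F(t+c,t-m)\in\Q[t]\qquad\text{whenever }|m+c|\leqslant N.
\end{equation}
In particular, for $0\leqslant c\leqslant N$ the function $t^aF(t+c,t)$ is a polynomial. Its degree is less than $D$, because $y^aF(t,y)$ involves only negative powers of $y$. So $R_{a,c}$ is a polynomial of degree at most $D$ for $0\leqslant c\leqslant N$.

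\smallskip
\emph{Step 2: their span.} Let $\mu$ be the least integer such that $\tau^\mu v$ lies in the $\Q(t)$-span $\M$ of $v,\tau v,\ldots,\tau^{\mu-1}v$. These $\mu$ vectors form a basis of $\M$, and $\tau\M=\M$. We claim that
\begin{equation}\label{Span}
\M=\Q(t)^\alpha\oplus(\Q(t)\otimes\V')
\end{equation}
for some non-zero $\Q$-subspace $\V'\subset\V_S$.

A subspace of $\Q(t)^j$ that is invariant under $t\mapsto t+1$ is defined over $\Q$. Indeed, its reduced echelon basis is invariant, so the entries of that basis are constant. This applies to the projection of $\M$ to the second summand, which therefore equals $\Q(t)\otimes\V'$ for some $\V'$. Here $\V'\neq0$ because $F\neq0$. It also applies to $\M_0=\M\cap\Q(t)^\alpha$.

Suppose that $\M_0\neq\Q(t)^\alpha$. Then some non-zero vector $(\gamma_a)\in\Q^\alpha$ is orthogonal to $\M_0$. Take a non-zero $f\in\V'$ and an element $v'=((U_a)_a;f)$ of $\M$. Since $\tau v'-v'\in\M_0$, the rational function $U=\sum_a\gamma_aU_a$ satisfies
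\[
U(t+1)-U(t)=2f(t)\sum_{a=0}^{\alpha-1}\gamma_at^a.
\]
The right side is a non-zero Laurent polynomial in negative powers of $t$. So it has exactly one pole, at $t=0$. If $U$ has no integer pole, the left side has none. Otherwise, let $m_1\leqslant m_2$ be the least and the greatest integer pole of $U$. Then the left side has poles at both $m_1-1$ and $m_2$. Each case is a contradiction, which proves \eqref{Span}.

\smallskip
\emph{Step 3: the determinant.} Let $S'$ be the largest order of the pole of an element of $\V'$. Choose a basis $g_1,\ldots,g_{\omega'}$ of $\V'$ in which $g_1$ has a pole of order $S'$. Then $1\leqslant\omega'\leqslant\omega_{S'}$ and $\mu=\alpha+\omega'\leqslant s$. Write $F(t,y)=\sum_\nu\widetilde P_\nu(t)g_\nu(y)$. The $\widetilde P_\nu$ are polynomials of degree at most $D$.

Let $W(t)$ be the determinant whose row of index $c$, for $0\leqslant c<\mu$, is
\[
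\big(R_{0,c}(t),\ldots,R_{\alpha-1,c}(t),\ \widetilde P_1(t+c),\ldots,\widetilde P_{\omega'}(t+c)\big).
\]
By Steps 1 and 2, $W$ is a non-zero polynomial of degree at most $\mu D$. To the column of index $a$ we add, for each $\nu$, the column of $\widetilde P_\nu$ multiplied by $G(y^ag_\nu;t)$. By \eqref{ShiftA}, the rows become
\begin{equation}\label{Rows}
\big(A_0(t+c),\ldots,A_{\alpha-1}(t+c),\ \widetilde P_1(t+c),\ldots,\widetilde P_{\omega'}(t+c)\big).
\end{equation}
These entries are holomorphic at all the points considered below.

At least $M(6n-s)$ points $\theta$ satisfy $\theta+c\in\Theta_{3n}$ for all $0\leqslant c<\mu$. At such a point, each of the first $\alpha$ columns of \eqref{Rows} vanishes to order at least $\sigma$.

At least $2N-s$ integers $m$ satisfy $|m+c|\leqslant N$ for all $0\leqslant c<\mu$. For such an $m$, put $h_\nu(t)=(t-m)^{S'}g_\nu(t-m)$. These are polynomials, and $h_1(m)\neq0$. Replace the column of $\widetilde P_1$ by the column with entries
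\[
\sum_\nu h_\nu(t)\widetilde P_\nu(t+c)=(t-m)^{S'}F(t+c,t-m).
\]
This multiplies $W$ by $h_1$, so it does not change the order of $W$ at $m$. By \eqref{ShiftFree}, the new column vanishes at $m$ to order at least $S'$.

The two kinds of zeros come from different columns, so their orders add if some $\theta$ coincides with some $m$. Therefore
\[
(\alpha+\omega_{S'})D\geqslant\deg W\geqslant\alpha\sigma M(6n-s)+S'(2N-s).\qedhere
\]
\end{proof}

\section{Extrapolation procedure and proof of the theorems}\label{SecProof}

We use Siegel's lemma in the following form \cite[Lemma 2.9.1]{BG06}. Consider $\mathcal E$ homogeneous linear equations in $\mathcal U>\mathcal E$ unknowns, with integer coefficients of absolute value at most $C\geqslant1$. Then there is a non-zero integer solution whose entries have absolute value at most $(\mathcal UC)^{\mathcal E/(\mathcal U-\mathcal E)}$.

\begin{proof}[Proof of Proposition \ref{PropMain}]
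Define
\begin{equation}\label{DefLambda}
\lambda=\min_{\substack{S\leqslant s\\ \omega_S\geqslant1}}\frac{32S+4T}{\alpha+\omega_S},
\end{equation}
and let $S$ attain the minimum. Since $\omega_S\leqslant S-\alpha$, we have $\lambda\geqslant32$. Taking $S=s$ in \eqref{DefLambda} shows that $\lambda\leqslant4(8s+T)/(\alpha+\dim\V)$.

Suppose that the proposition is false. As $\alpha\sigma^2M^2=T\sigma M$, the last bound then gives
\begin{equation}\label{Key}
\Big(1+\frac{8s}T\Big)\lambda L<\sigma M.
\end{equation}
Let $n$ be large and put $D=\lfloor\lambda n\rfloor$. Then $D\geqslant32n=2N$, as required.

\smallskip
\emph{Construction.} We impose $\pi_{i,m}=0$ for all $1\leqslant i\leqslant S$ and $|m|\leqslant N$. We also impose $\rho_{a,e,\theta}=0$ for all $a<\alpha$, $e<\sigma$ and $\theta\in\Theta_n$. The numbers of equations and of unknowns are
\[
\mathcal E=S(32n+1)+2Tn,\qquad\mathcal U=(\alpha+\omega_S)(D+1)\geqslant(32S+4T)n.
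\]
Hence $\mathcal U-\mathcal E\geqslant2Tn-S$ and $\mathcal E/(\mathcal U-\mathcal E)\leqslant1+16s/T+O(1/n)$. By Lemma \ref{LemArith} and Siegel's lemma, there is a non-zero integer solution whose entries are bounded by a number $H$ with
\[
\log H\leqslant\Big(1+\frac{16s}T\Big)\lambda Ln+O(\log n).
\]

For this solution $F$ is pole-free. Moreover $F\neq0$. Otherwise each $R_a=A_a$ would have $2\sigma Mn$ zeros counted with multiplicity, while $D<\sigma Mn$ by \eqref{Key}. All the unknowns would then be zero.

\smallskip
\emph{Extrapolation.} Let $\theta\in\Theta_{3n}$, $a<\alpha$ and $e<\sigma$. By Lemma \ref{LemArith}, the number $\kappa q_\theta^{2D}\Delta\rho_{a,e,\theta}$ is an integer. By Lemma \ref{LemAnalysis} and \eqref{BoundL}, its absolute value is at most
\[
\exp\big(\log H+LD-2\sigma Mn+O(\log n)\big)\leqslant\exp\Big(2n\Big(\Big(1+\frac{8s}T\Big)\lambda L-\sigma M\Big)+O(\log n)\Big).
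\]
By \eqref{Key}, this is less than $1$ for large $n$, uniformly in $\theta$. So all the $\rho_{a,e,\theta}$ vanish. By Lemma \ref{LemLin}, every $A_a$ vanishes to order at least $\sigma$ on the whole of $\Theta_{3n}$.

\smallskip
\emph{Contradiction.} Lemma \ref{LemZero} now provides $S'\leqslant s$ with $\omega_{S'}\geqslant1$ and
\[
(\alpha+\omega_{S'})\lambda n\geqslant(32S'+6T)n-s(s+T).
\]
By \eqref{DefLambda}, the left side is at most $(32S'+4T)n$. Thus $2Tn\leqslant s(s+T)$, which is false for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmRelations}]
Take $\alpha=\sigma=1$. By \eqref{DefZ}, the Laurent polynomial $\sum_{k=2}^sc_ky^{-k}$ is admissible exactly when $(c_2,\ldots,c_s)$ lies in the space of the theorem. If this space is non-zero, Proposition \ref{PropMain} bounds its dimension by $4L(8s+M)^2/M^2$, where $L=4\log((s+1)B)$.
\end{proof}

Applying Theorem \ref{ThmRelations} to coordinate vectors, we get
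\begin{equation}\label{RationalWeights}
\#\{2\leqslant k\leqslant s\mid\zeta^-(k,x)\in\Q\text{ for all }x\in\X\}\leqslant16\Big(1+\frac{8s}M\Big)^2\log((s+1)B).
\end{equation}

\begin{proof}[Proof of Theorem \ref{ThmAlmostAll}]
Let $u\geqslant1$ be a power of $2$. Take $B=\lfloor u^{1/4+\varepsilon}\rfloor$, and let $\X$ consist of all rational numbers in $[0,1)$ of denominator at most $B$. Then
\[
M=\sum_{q\leqslant B}\varphi(q)\gg B^2\gg u^{1/2+2\varepsilon}.
\]
If $k\in(u,2u]$ is an exception, then $\zeta^-(k,x)\in\Q$ for all $x\in\X$. By \eqref{RationalWeights} with $2u$ in place of $s$, there are $O(u^{1-4\varepsilon}\log(2u))$ such $k$. Since $\varepsilon<1/4$, summing over the powers of two $u<s$ gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorModulus}]
From the $\varphi(q)$ reduced fractions $a/q$, form $K=\lfloor\varphi(q)/M\rfloor$ disjoint sets of $M$ elements each. For an exceptional $k$, fewer than $K/2$ of the values $\zeta^-(k,a/q)$ are irrational. So more than $K/2$ of these sets carry only rational values in weight $k$. For each set, \eqref{RationalWeights} with $B=q$ bounds the number of weights in which this happens. Counting the pairs of a weight and a set gives the claim.
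\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmCount}]
Let $J$ be the set of integers counted in the theorem. Take
\[
\alpha=\sigma=\ell=\big\lceil20(s\log s)^{1/3}M^{-2/3}\big\rceil.
\]
Since $M^2\leqslant s\log s$, we have $\ell\leqslant21(s\log s)^{1/3}M^{-2/3}$. For large $s$ it follows that $\ell^2M\leqslant s$ and $L\leqslant12\log s$.

By \eqref{DefZ}, the monomial $y^{-k}$ is admissible whenever the interval $[k-\ell+1,k+\ell-1]$ lies in $[2,s]$ and does not meet $J$. There are $s-2\ell+1$ such intervals in $[2,s]$, and each element of $J$ lies in at most $2\ell-1$ of them. Hence
\[
\dim\V\geqslant s-(2\ell-1)(|J|+1).
\]
If $|J|+1\leqslant s/(4\ell)$, then $\dim\V\geqslant s/2$, and Proposition \ref{PropMain} gives
\[
\frac s2\leqslant\frac{48\log s\cdot(9s)^2}{\ell^3M^2}\leqslant\frac{3888}{8000}\,s,
\]
which is false. Therefore
\[
|J|+1>\frac s{4\ell}\geqslant\frac{(sM)^{2/3}}{84(\log s)^{1/3}},
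\]
and the stated bound follows for large $s$. For the last assertion, note that $\zeta^-(k,0)$ equals $2\zeta(k)$ for odd $k$ and $0$ for even $k$.
\end{proof}

\section{Remarks on the construction}\label{SecRemarks}

Inequality \eqref{Key} shows why many weights are easier to treat than one. Removing the poles takes about $2Ns$ conditions. If only one weight is available, this forces $\lambda\gg s$, and the number of points must exceed the weight. If a positive proportion of the weights is available and $T\leqslant s$, then $\lambda$ is bounded. The price is that the method does not identify any particular weight with an irrational value.

The remaining loss is the factor $1+8s/T$ in \eqref{Key}, which comes from the exponent in Siegel's lemma. Extrapolation yields only $O(Tn)$ new conditions. The zero estimate therefore gives a contradiction only when the unknowns outnumber the equations by $O(Tn)$, while the number of equations may be of order $sn$. For $\alpha=\sigma=1$ this factor produces the threshold $M\approx\sqrt{s\log s}$. For $M=1$ it produces the exponent $2/3$.

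If this factor could be replaced by a constant, the choice $\alpha=M=1$ with $\sigma$ of order $\log s$ would give $\mathcal N(s)\gg s/\log s$. With a larger surplus of unknowns, Siegel's lemma does give solutions of the required size. We are unable to show that one of them escapes the additional vanishing.

We have made no attempt to optimize the numerical constants.

\end{document}
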